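# Explicit codes with the Gilbert–Varshamov exponent over growing alphabets

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every q = 2^m and 0 < γ ≤ 1 we construct, in deterministic polynomial time, a family of (nq/γ²)·(q/γ)^{o(1)} linear maps F₂ⁿ → F₂^m under which every nonzero input takes every value with probability (1 ± γ)/q. The size is optimal up to the subpolynomial factor. Earlier explicit constructions had q² in place of q.

As a consequence we get explicit codes of rate R^{1+o(1)}, where R is the Gilbert–Varshamov rate, uniformly over all distances and all alphabet sizes 2^m. At distance 1−ε and alphabet size O(1/ε), this raises the explicit rate from about ε² to ε^{1+o(1)}. The codes are list decodable almost to the Johnson radius, in time polynomial in all parameters. The case q = 2 is a short proof of Ta-Shma's theorem that uses no expanders.

## 1. Introduction

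Let F be a field with r elements, let q = r^m, and let 0 < γ ≤ 1. The main case is r = 2. A list of F-linear maps h₁,…,h_N : Fⁿ → F^m is **γ-balanced** if

$$\Bigl|\Pr_{\sigma\in[N]}[h_\sigma(x)=y]-\frac1q\Bigr|\le\frac{\gamma}{q}\qquad\text{for all }x\neq0\text{ and all }y .$$

The map x ↦ (h_σ(x))_σ is then a q-ary code of relative distance at least 1 − (1+γ)/q. For q = 2 a balanced family is a small-bias set [NN], or equivalently an expanding generating set of F₂ⁿ. For constant γ it is an almost-universal hash family with essentially the shortest possible output.

For fixed r and n ≥ m, a random family of size O(nq/γ²) is balanced. Matching this explicitly is the low-rate form of the problem of attaining the Gilbert–Varshamov (GV) bound.

### Previous results

**Fixed alphabets.** For q = 2, Ta-Shma [Ta] obtained size n/γ^{2+o(1)} using walks on a wide replacement product. Cohen and Cohen [CC] reduced the subpolynomial factor. Hsieh, Mohanty and Zhang [HMZ] gave a simpler expander-walk construction.

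**Growing alphabets.** Jalan and Moshkovitz [JM] extended Ta-Shma's method to abelian groups. Applied to F_qⁿ with bias γ/q, their theorem gives balanced families of size n(q/γ)^{2+o(1)}. Concatenated Reed–Solomon codes, as in [AGHP], give O((nq/γ)²). Concatenated algebraic-geometry (AG) codes give about nq²/γ³. All of these lose a factor q against the random bound, and to our knowledge no explicit construction avoided this loss.

The gap is clearest at distance 1−ε. Random codes have rate ε^{1+o(1)} over an alphabet of size O(1/ε). AG codes have rate Ω(ε), but need alphabet size Ω(1/ε²). Over an alphabet of size O(1/ε), the constructions above have rate about ε². See [LM] for recent work on explicit codes at this distance.

**Decoding.** Variants of Ta-Shma's codes can be decoded efficiently [JQST, JST], and Richelson and Roy [RR] list decode them up to the Johnson radius. The latter algorithm runs in polynomial time for each fixed γ.

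### New results

Logarithms are base 2. Put

$$L=\log(4q/\gamma),\qquad \lambda=\sqrt{L\log L},\qquad \Delta=(r\,2^{\lambda})^{C},$$

where C is a sufficiently large absolute constant. For fixed r we have Δ = (q/γ)^{o(1)}.

**Theorem 1.** For all F, n, m and γ, a γ-balanced family of size

$$N\le \Delta\cdot\frac{nq}{\gamma^2}$$

can be constructed deterministically in time poly(n, q, 1/γ).

Every balanced family with n large has size Ω(nq/(γ²L)); see Section 5. So the exponents of n, q and γ are all optimal.

**Theorem 2.** The family of Theorem 1 has the following deterministic decoder. Its input is a function w : [N] × F^m → ℚ with Σ_y w(σ,y) = 0 for every σ. It lists all x with

$$\sum_\sigma w(\sigma,h_\sigma(x))>\Delta\sqrt{\gamma N/q}\;\|w\|_2 ,$$

in time polynomial in n, q, 1/γ and the bit length of w. In particular, it finds all codewords that agree with a given word on a fraction at least 1/q + Δ√(γ/q) of the coordinates.

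Up to the factor Δ, this is the Johnson radius.

**Corollary 3 (the GV exponent).** Fix r. Let q be any power of r, let 0 < δ < 1 − 1/q, and let R = 1 − H_q(δ) be the GV rate. Put Λ = log(4/R). There is an explicit family of F-linear codes over an alphabet of size q, with relative distance at least δ and rate at least

$$R\cdot 2^{-O(\sqrt{\Lambda\log\Lambda})}.$$

The implied constant depends only on r. In particular, there are explicit codes of distance 1−ε and rate ε^{1+o(1)} over an alphabet of size less than 4/ε.

A binary matrix is *D-disjunct* if no column is covered by the union of D others. Such matrices are the standard designs for non-adaptive group testing.

**Corollary 4 (group testing).** There are D-disjunct matrices with M columns and D^{2+o(1)} log M rows, each column of which is computable in deterministic time poly(D, log M). Any set of at most D defective items can be recovered in the same time.

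For large M the lower bound is Ω(D² log M / log D) [DR]. Earlier constructions this explicit use O(D² log² M) rows [KS], or O(D³ log M) rows via AG codes. The bound O(D² log M) was known with construction time poly(M) [PR], or with randomness [INR].

**Limits.** The factor Δ remains, so explicit binary codes of rate Ω(ε²) are still open. At q = 2 our overhead is 2^{O(√(L log L))}, compared with Ta-Shma's 2^{O(L^{2/3}(log L)^{1/3})}. We do not claim a smaller size than [CC] in that case; what is new there is the proof and the decoder. The codes are linear over F rather than over F_q, and the bounds are near-optimal only when r = (q/γ)^{o(1)}.

### The idea

Concatenation pays for two independent seeds. One selects a coordinate of an outer code, and the other hashes the symbol found there. We make one seed do both jobs.

We hash in several short rounds. The hash seeds of all earlier rounds serve as the address of the outer coordinate read in the next round. A nonzero outer codeword has few zero coordinates *in absolute number*, so it does not matter how the addresses are correlated with earlier outputs. This gives balance up to a subpolynomial factor. A triangular convolution then sharpens that factor to 1 ± γ.

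The reuse of seeds is loosely in the spirit of block-source extraction [NZ], and the convolution is Toeplitz hashing [MNT]. The decoder passes weights from inner codes to an outer soft decoder, as in [GS00].

## 2. The outer code

We need a code with few zeros over a large alphabet. AG codes provide one. The only work in this section is to obtain every message length with a constant-factor loss.

Let ℓ ≥ 7 be a power of a prime p, and let Ω = {ω ∈ F_{ℓ²} : ω^ℓ + ω = 0}. This is an additive group of order ℓ. The Garcia–Stichtenoth tower consists of the function fields

$$\mathcal F_e=\mathbb F_{\ell^2}(x_1,\dots,x_e),\qquad x_{i+1}^\ell+x_{i+1}=\frac{x_i^\ell}{x_i^{\ell-1}+1}.$$

We use two known facts about it.

**Fact A** [GS96, SAKSD]. The field 𝓕_e has genus g < ℓ^e. The function x₁ has a unique pole P_∞, which is rational. The places x₁ = α with α ∈ F_{ℓ²} ∖ Ω split completely, giving a set 𝒫 of ℓ^e(ℓ−1) rational places. An explicit basis of the Riemann–Roch space 𝓛(2ℓ^e P_∞), together with its values on 𝒫, can be computed deterministically in time poly(|𝒫|).

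**Fact B** (soft decoding [GS99, KV]). Put μ = 2ℓ^e. Given nonnegative rational weights ω on 𝒫 × F_{ℓ²}, one can list in deterministic polynomial time all f ∈ 𝓛(μP_∞) with

$$\sum_{P\in\mathcal P}\omega(P,f(P))>2\sqrt\mu\,\|\omega\|_2 .$$

Fact B is used only for decoding. It is the Guruswami–Sudan algorithm with multiplicities proportional to the weights, followed by power-series root finding [RoRu, WS]. That algorithm needs bases of the spaces 𝓛(jP_∞) and their local expansions at 𝒫. The bases come from [SAKSD], and the expansions come from Hensel lifting in the tower equations.

**Lemma 5.** Let F be a subfield of F_{ℓ²}, and let n ≥ 1. In time poly(n, ℓ) one can construct an integer z ≤ 2pn and an F-linear map

$$E:F^n\to(\mathbb F_{\ell^2})^{z(\ell-1)/2}$$

with the following properties.

1. For x ≠ 0, the word E(x) has at most z zero coordinates.
2. Given nonnegative rational weights ω, one can list in polynomial time all x with Σ_v ω(v, E_v(x)) > 2√z ‖ω‖₂.

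*Proof.* Choose e with ℓ^{e−1} ≤ n < ℓ^e. The group Ω acts on 𝓕_e by translating x_e. This action fixes P_∞ and permutes 𝒫 freely. Choose a subgroup Γ ≤ Ω such that ν = ℓ^e/|Γ| lies in [n, pn), and put z = 2ν.

By the Hurwitz formula, the genus g′ of the fixed field of Γ satisfies g′ − 1 ≤ (g−1)/|Γ| < ν. Hence g′ ≤ ν. The Γ-orbits on 𝒫 give ν(ℓ−1) rational places of the fixed field. The place P_∞ is totally ramified over a rational place P′.

By Riemann–Roch, dim 𝓛(zP′) ≥ ν + 1 > n. A nonzero member of this space has at most z zeros. Embed Fⁿ linearly in 𝓛(zP′), and let E be evaluation on the orbits. This gives property 1.

The space 𝓛(zP′) is the Γ-invariant part of 𝓛(2ℓ^e P_∞). Evaluation on 𝒫 is injective on the latter space, since 2ℓ^e < |𝒫|. So a function is invariant exactly when its evaluation vector is constant on orbits. We can therefore compute E from Fact A by linear algebra.

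For property 2, copy the weights of each orbit to all of its points. This multiplies scores by |Γ| and the norm by √|Γ|. Since μ = |Γ|z, Fact B gives the stated threshold. ∎

When log n ≤ L^{O(1)}, a Reed–Solomon code can replace E, after adjusting the constants below. In that range the construction is entirely elementary.

## 3. Proof of Theorem 1

### 3.1 Parameters

Let d be the least power of r with d ≥ 2^{15λ}, and let K = F_d. Put

$$u=\lceil\log_d q\rceil,\qquad s=\lceil\log_d(2/\gamma)\rceil+2,\qquad t=s+u,\qquad k=2t .$$

Since L ≥ 3, we have 4 ≤ t ≤ L/(15λ) + 4 ≤ 5√(L/log L). Hence 8 ≤ k ≤ 10√L ≤ L³, and t log k ≤ 15λ. This gives

$$k^t\le d,\qquad q\le d^u\le dq,\qquad 2d^2/\gamma\le d^s\le 2d^3/\gamma. \tag{1}$$

Apply Lemma 5 with ℓ = d^t. The alphabet F_{ℓ²} has dimension k over K. Identify it K-linearly with the space

$$\mathcal Q=\{c_1X+c_2X^2+\dots+c_kX^k : c_i\in K\}.$$

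Every nonzero member of 𝒬 is nonconstant, so it takes each value at most k times.

### 3.2 Hashing along a tree

For 0 ≤ i ≤ t let V_i = [z] × K^i. These sets are the levels of a forest, in which the children of v ∈ V_i are the pairs (v,a) with a ∈ K.

The length of E is z(d^t−1)/2 ≥ zd^{t−1}. So for each i < t we can fix an injection of V_i into the coordinates of E. For v ∈ V_i, write E_v(x) ∈ 𝒬 for the corresponding coordinate.

Define F-linear maps H_v : Fⁿ → K^i for v ∈ V_i. At a root, H_v(x) is the empty string. At a child,

$$H_{(v,a)}(x)=\bigl(H_v(x),\;E_v(x)(a)\bigr).$$

Thus a is the evaluation point in the current round, and is part of the address in every later round.

**Lemma 6.** For x ≠ 0, 0 ≤ i ≤ t and y ∈ K^i,

$$\Pr_{v\in V_i}[H_v(x)=y]\le 2d^{\,2-i}.$$

*Proof.* Call v ∈ V_j a *survivor* if H_v(x) = (y₁,…,y_j). Let Z_j be the number of survivors in V_j, so Z₀ = z. The parent of a survivor is a survivor.

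A survivor v with E_v(x) ≠ 0 has at most k surviving children. At most z nodes of V_j have E_v(x) = 0, and each has d children. Therefore

$$Z_{j+1}\le kZ_j+zd .$$

Since k ≥ 2, this gives Z_{j+1} + zd ≤ k(Z_j + zd). Hence Z_i ≤ 2zd·k^i ≤ 2zd² by (1). Divide by |V_i| = zd^i. ∎

Lemma 6 already implies Ta-Shma's theorem. Take r = 2 and concatenate the maps H_v, v ∈ V_t, with the Hadamard code. The result has length zd^{2t} and bias at most 2d^{2−t}.

### 3.3 Sharpening the balance

Call a function T : K^u → K^u **causal** if its j-th output depends only on its first j inputs, for every j. It need not be linear.

For α ∈ K^{u+s}, let α′ denote its first u entries. For c ∈ K^s define c∗α ∈ K^u by

$$(c*\alpha)_j=\sum_{i=1}^s c_i\,\alpha_{j+i}.$$

**Lemma 7.** If c ≠ 0, T is causal and α is uniform in K^{u+s}, then T(α′) + c∗α is uniform in K^u.

*Proof.* Let i ≥ 1 be the largest index with c_i ≠ 0. The j-th output equals c_i α_{j+i} plus a function of α₁,…,α_{j+i−1}. All earlier outputs are also functions of α₁,…,α_{j+i−1}. So each output is uniform given the earlier ones. ∎

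We can now define the family. A seed is a pair σ = (ρ, α) ∈ V_s × K^{u+s}. It determines a leaf (ρ, α′) ∈ V_t. Split the hash value at this leaf as

$$H_{(\rho,\alpha')}(x)=\bigl(c,\;T(\alpha')\bigr)\in K^s\times K^u. \tag{2}$$

For fixed x and ρ, the vector c = H_ρ(x) does not depend on α, and T is causal. Fix an F-linear surjection π : K^u → F^m, and define

$$Y_\sigma(x)=T(\alpha')+c*\alpha,\qquad h_\sigma=\pi\circ Y_\sigma .$$

For each seed these maps are F-linear in x.

**Balance.** Fix x ≠ 0 and y ∈ K^u. Put θ = Pr_ρ[H_ρ(x) = 0]. Given any ρ with c ≠ 0, the value Y_σ(x) is uniform by Lemma 7. When c = 0, it equals T(α′). Hence

$$\Pr_\sigma[Y_\sigma(x)=y]=(1-\theta)\,d^{-u}+\Pr_{v\in V_t}[H_v(x)=(0,y)].$$

By Lemma 6, both θ and d^u·Pr_v[H_v(x) = (0,y)] lie in the interval [0, 2d^{2−s}]. By (1), 2d^{2−s} ≤ γ. Therefore

$$\bigl|\,d^u\Pr_\sigma[Y_\sigma(x)=y]-1\,\bigr|\le\gamma .$$

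Summing over a fibre of π shows that the family (h_σ) is γ-balanced.

**Size and time.** By (1),

$$N=z\,d^{2s+u}\le 8rn\,d^7\,q/\gamma^2 .$$

Since d < r·2^{15λ}, this is at most Δnq/γ². Both d and ℓ = d^t ≤ 2d⁴q/γ are polynomial in q/γ. So the fields, the code E and all the maps can be computed in time poly(n, q, 1/γ). This proves Theorem 1. ∎

## 4. Proof of Theorem 2

All norms in this section are Euclidean. We first decode the tree hash, and then reduce Theorem 2 to that case. We begin with a weighted Johnson bound.

**Lemma 8.** Let w : K × K → ℝ_{≥0} have norm at most W. For P ∈ 𝒬 put ψ(P) = Σ_a w(a, P(a)), and call P *heavy* if ψ(P) > √(2k)·W. Then

$$\sum_{P\text{ heavy}}\psi(P)^2\le 2dW^2 .$$

*Proof.* Let A be this sum. We may assume A > 0, so W > 0. Let B be the sum of ψ(P) over heavy P. Then B ≤ A/(√(2k)·W).

Let f be the sum, over heavy P, of ψ(P) times the indicator of the graph of P. Each graph has d points, and two distinct graphs share at most k. So ‖f‖² ≤ dA + kB². By Cauchy–Schwarz,

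$$A^2=\langle f,w\rangle^2\le W^2(dA+kB^2)\le dW^2A+A^2/2 .$$

Hence A ≤ 2dW². ∎

**Lemma 9.** Given nonnegative rational weights w on V_t × K^t, one can list in polynomial time all x with

$$\sum_{v\in V_t}w(v,H_v(x))>4d^{3/2}\sqrt z\,\|w\| .$$

*Proof.* Let U_i = V_i × K^i. The children of ξ = (v,y) ∈ U_i are the d² pairs ((v,a),(y,b)) with a, b ∈ K.

Put w_t = w. For i < t, let w_i(ξ) be the norm of w_{i+1} on the children of ξ, rounded up to an integer power of two. A zero norm stays zero. Then ‖w_i‖ ≤ B for all i, where B = 2^t‖w‖.

For ξ = (v,y) ∈ U_i with i < t, and P ∈ 𝒬, put

$$\psi_\xi(P)=\sum_{a\in K}w_{i+1}\bigl((v,a),(y,P(a))\bigr).$$

Say that P is heavy at ξ if ψ_ξ(P) > √(2k)·w_i(ξ). Let ω_i(v,P) be the maximum of ψ_{(v,y)}(P) over those y for which P is heavy at (v,y). If there is no such y, let ω_i(v,P) = 0. Applying Lemma 8 at every ξ gives

$$\|\omega_i\|^2\le 2d\,\|w_i\|^2\le 2dB^2 .$$

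The algorithm runs the decoder of Lemma 5 on each of ω₀,…,ω_{t−1}, extended by zero to the unused coordinates of E. It outputs those candidates that satisfy the inequality in the statement. The sets U_i and 𝒬 have polynomial size, so this takes polynomial time.

Suppose that none of the t calls returns x. Then for every i < t,

$$\sum_{v\in V_i}\omega_i(v,E_v(x))\le 2\sqrt z\cdot\sqrt{2d}\,B\le\beta,\qquad\text{where }\beta=3\sqrt{dz}\,B .$$

Put S_i = Σ_{v∈V_i} w_i(v, H_v(x)). By Cauchy–Schwarz, S₀ ≤ √z·B. Now split the terms according to whether E_v(x) is heavy at (v, H_v(x)):

$$S_{i+1}=\sum_{v\in V_i}\psi_{(v,H_v(x))}\bigl(E_v(x)\bigr)\le\sqrt{2k}\,S_i+\beta .$$

Since √(2k) ≥ 2, we get S_{i+1} + β ≤ √(2k)·(S_i + β). Therefore

$$S_t\le(2k)^{t/2}\cdot4\sqrt{dz}\,B=4\sqrt{dz}\,(8k)^{t/2}\|w\|\le 4d^{3/2}\sqrt z\,\|w\| .$$

The last step uses k ≥ 8 and k^t ≤ d. So x does not satisfy the inequality in the statement. ∎

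*Proof of Theorem 2.* The proof has three steps.

**Step 1: orthogonal subspaces.** For c ∈ K^s and a causal T, define a real function on K^{u+s} × K^u by

$$f_{c,T}(\alpha,y)=\mathbf 1[\,y=T(\alpha')+c*\alpha\,]-d^{-u}.$$

Let 𝒲_c be the span of these functions over all causal T. Every f ∈ 𝒲_c satisfies Σ_y f(α,y) = 0 for each α.

For c₁ ≠ c₂, Lemma 7 applied to c₁ − c₂ and T₁ − T₂ gives

$$\langle f_{c_1,T_1},f_{c_2,T_2}\rangle=\#\{\alpha:(T_1-T_2)(\alpha')+(c_1-c_2)*\alpha=0\}-d^s=0 .$$

So the spaces 𝒲_c are mutually orthogonal. Let Π_c be the orthogonal projection onto 𝒲_c.

These projections are computable in polynomial time. Indeed, 𝒲_c is the column space of the rational matrix 𝔼_T[f_{c,T} f_{c,T}^⊤], where T is a uniformly random causal function. Each entry of this matrix is determined by the joint law of T at two inputs. If the longest common prefix of the inputs has length j, then the two outputs share a uniform prefix of length j, and their remaining entries are independent and uniform.

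**Step 2: weights on the tree.** Given the input w, put w_ρ(α,y) = w((ρ,α), π(y)). These functions also sum to zero over y. By (1),

$$\sum_\rho\|w_\rho\|^2=(d^u/q)\,\|w\|^2\le d\,\|w\|^2 .$$

Write α = (α′, α″) with α″ ∈ K^s. Define weights on V_t × K^t by

$$w'\bigl((\rho,\alpha'),(c,y)\bigr)=\Bigl|\sum_{\alpha''\in K^s}(\Pi_cw_\rho)(\alpha,\;y+c*\alpha)\Bigr| .$$

By Cauchy–Schwarz and the orthogonality of the spaces 𝒲_c,

$$\|w'\|^2\le d^s\sum_{\rho,c}\|\Pi_cw_\rho\|^2\le d^{s+1}\|w\|^2 .$$

**Step 3: comparing scores.** Fix x and ρ, and let c and T be as in (2). Using the zero sums over y,

$$\sum_\alpha w\bigl((\rho,\alpha),h_{(\rho,\alpha)}(x)\bigr)=\langle w_\rho,f_{c,T}\rangle=\langle\Pi_cw_\rho,f_{c,T}\rangle\le\sum_{\alpha'}w'\bigl((\rho,\alpha'),(c,T(\alpha'))\bigr).$$

Summing over ρ gives Σ_σ w(σ, h_σ(x)) ≤ Σ_{v∈V_t} w′(v, H_v(x)). So Lemma 9, applied to w′, finds every x whose score under w exceeds

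$$4d^{3/2}\sqrt z\cdot d^{(s+1)/2}\|w\|=4d^2\sqrt{N/d^t}\,\|w\|\le 3d\sqrt{\gamma N/q}\,\|w\| .$$

Here we used N = zd^{s+t} and d^t ≥ 2d²q/γ. Since 3d ≤ Δ, the first assertion follows.

For a received word (y_σ), take w(σ,y) = **1**[y = y_σ] − 1/q. Then ‖w‖² < N, and the second assertion follows. ∎

## 5. Consequences and optimality

**Proof of Corollary 3.** Put η = 1 − 1/q − δ. We first bound R in two ways.

The function 1 − H_q is convex, equals 1 at 0, and vanishes at 1 − 1/q. Hence R ≤ 2η.

Also, R ln q is the relative entropy of Bernoulli(1/q + η) with respect to Bernoulli(1/q). This is at most the χ²-divergence, which is η²q²/(q−1). Hence R ≤ 3qη².

*Case 1: q < 2/η.* Apply Theorem 1 with γ = qη/2. The distance is at least δ, and the rate is

$$\frac{n}{mN}\ge\frac{q\eta^2}{4m\Delta}\ge\frac{R}{12m\Delta}.$$

*Case 2: q ≥ 2/η.* Let q′ = r^{m′} be the least power of r that is at least 2/η. Then q′ ≤ q and q′ < 2r/η. Apply Theorem 1 with alphabet size q′ and γ = 1. The resulting code has distance at least 1 − η ≥ δ.

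Place ⌊m/m′⌋ independent codewords side by side, and pad each symbol with zeros to lie in F^m. The distance is unchanged, and the rate is at least

$$\frac{1}{2m'\Delta q'}\ge\frac{R}{8rm'\Delta}.$$

In both cases the parameter L of Theorem 1 is at most log(8r/η) ≤ log(16r/R). It also bounds m in Case 1 and m′ in Case 2. The general rate bound follows.

For the last assertion, apply Theorem 1 with r = 2, γ = 1 and q the power of two in [2/ε, 4/ε). ∎

**Proof of Corollary 4.** Identify the items with vectors in F₂ⁿ, where n = ⌈log M⌉. Apply Theorem 1 with γ = 1 and a power of two q > 4Δ²D. Since Δ = q^{o(1)}, we may take q = D^{1+o(1)}.

Following [KS], index the tests by pairs (σ,y), and put item x in test (σ,y) when h_σ(x) = y. There are Nq = D^{2+o(1)}n tests, and each column is computable in time poly(D, n). Each item lies in N tests, and two items share at most 2N/q < N/D tests. So the matrix is D-disjunct.

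To decode, let B_σ be the set of y for which test (σ,y) is positive. Then |B_σ| ≤ D. Put w(σ,y) = **1**[y ∈ B_σ] − |B_σ|/q, so ‖w‖² ≤ ND. Every defective item has score at least N/2, while the threshold in Theorem 2 is at most ΔN√(D/q) < N/2. So all defectives are listed. By disjunctness, discarding the listed items that lie in a negative test leaves exactly the defectives. ∎

**The lower bound.** Given a γ-balanced family, associate to each x ∈ Fⁿ the vector (**1**[h_σ(x) = y] − 1/q)_{σ,y} ∈ ℝ^{Nq}, scaled to unit length. Distinct vectors have inner product at most τ = γ/(q−1) in absolute value.

Alon [Al] proved that M unit vectors with this property span a space of dimension Ω(log M/(τ² log(1/τ))), provided M^{−1/2} ≤ τ < 1/2. Take M = rⁿ. For r^{−n/2} ≤ τ < 1/2 this gives

$$N=\Omega\!\left(\frac{nq}{\gamma^2L}\right).$$

So Theorem 1 is optimal in this range up to a factor O(ΔL).

## References

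- [AGHP] N. Alon, O. Goldreich, J. Håstad, R. Peralta. Simple constructions of almost k-wise independent random variables. *Random Structures & Algorithms*, 1992.
- [Al] N. Alon. Perturbed identity matrices have high rank: proof and applications. *Combin. Probab. Comput.*, 2009.
- [CC] G. Cohen, I. Cohen. Wide replacement products meet Gray codes: toward optimal small-bias sets. CCC 2026; ECCC TR25-179.
- [DR] A. D'yachkov, V. Rykov. Bounds on the length of disjunctive codes. *Problems Inform. Transmission*, 1982.
- [GS96] A. Garcia, H. Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. *J. Number Theory*, 1996.
- [GS99] V. Guruswami, M. Sudan. Improved decoding of Reed–Solomon and algebraic-geometry codes. *IEEE Trans. Inform. Theory*, 1999.
- [GS00] V. Guruswami, M. Sudan. List decoding algorithms for certain concatenated codes. STOC 2000.
- [HMZ] J.-T. Hsieh, S. Mohanty, R. Y. Zhang. Explicit almost-optimal ε-balanced codes via free expander walks. arXiv:2601.12606.
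- [INR] P. Indyk, H. Ngo, A. Rudra. Efficiently decodable non-adaptive group testing. SODA 2010.
- [JM] A. Jalan, D. Moshkovitz. Near-optimal Cayley expanders for abelian groups. arXiv, 2021.
- [JQST] F. G. Jeronimo, D. Quintana, S. Srivastava, M. Tulsiani. Unique decoding of explicit ε-balanced codes near the Gilbert–Varshamov bound. FOCS 2020.
- [JST] F. G. Jeronimo, S. Srivastava, M. Tulsiani. Near-linear time decoding of Ta-Shma's codes via splittable regularity. STOC 2021.
- [KS] W. Kautz, R. Singleton. Nonrandom binary superimposed codes. *IEEE Trans. Inform. Theory*, 1964.
- [KV] R. Koetter, A. Vardy. Algebraic soft-decision decoding of Reed–Solomon codes. *IEEE Trans. Inform. Theory*, 2003.
- [LM] X. Li, S. Mao. Improved explicit near-optimal codes in the high-noise regimes. arXiv:2410.15506.
- [MNT] Y. Mansour, N. Nisan, P. Tiwari. The computational complexity of universal hashing. STOC 1990.
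- [NN] J. Naor, M. Naor. Small-bias probability spaces: efficient constructions and applications. *SIAM J. Comput.*, 1993.
- [NZ] N. Nisan, D. Zuckerman. Randomness is linear in space. *J. Comput. System Sci.*, 1996.
- [PR] E. Porat, A. Rothschild. Explicit non-adaptive combinatorial group testing schemes. ICALP 2008.
- [RoRu] R. Roth, G. Ruckenstein. Efficient decoding of Reed–Solomon codes beyond half the minimum distance. *IEEE Trans. Inform. Theory*, 2000.
- [RR] S. Richelson, S. Roy. Gilbert and Varshamov meet Johnson: list-decoding explicit nearly-optimal binary codes. FOCS 2023.
- [SAKSD] K. Shum, I. Aleshnikov, P. V. Kumar, H. Stichtenoth, V. Deolalikar. A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert–Varshamov bound. *IEEE Trans. Inform. Theory*, 2001.
- [Ta] A. Ta-Shma. Explicit, almost optimal, ε-balanced codes. STOC 2017.
- [WS] X.-W. Wu, P. Siegel. Efficient root-finding algorithm with application to list decoding of algebraic-geometric codes. *IEEE Trans. Inform. Theory*, 2001.
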